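\documentclass{amsart}

\usepackage{amssymb,mathtools,mathrsfs,hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\br}{\overline}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\Ch}{\mathcal C}
\newcommand{\dimh}{\dim_{\mathscr H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\area}{Area}

\begin{document}
\title[The least dimension of a disk packing]{The Apollonian gasket has the least Hausdorff dimension among residual sets of disk packings}
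\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Disk packing, Apollonian gasket, residual set, Hausdorff dimension, convex curve, maximum principle}
\subjclass[2020]{Primary 52C15, 28A78; Secondary 30F40, 52C26.}

\begin{abstract}
Let $\delta=1.30568\ldots$ be the Hausdorff dimension of the Apollonian gasket. We prove that the residual set of every planar disk packing has positive Hausdorff $\delta$-measure near each of its points. This solves a problem of Melzak and gives the optimal constant in the theorems of Larman and of Maio--Ntalampekos for disks. For packings by smooth curves $C$ of curvature at least $k/\length(C)$, we show that the least possible dimension tends to $\delta$ as $k\to2\pi$, and that its excess over $1$ is comparable to $1/\log(10/k)$ in the whole range $0<k\leq 2\pi$.
\end{abstract}

\maketitle

\section{Introduction}

A \textit{packing} inside an open set $\Omega\subset\R^2$ is a sequence $\mathcal P_\Omega=\{D_i\}_{i\in\N}$ of pairwise disjoint open Jordan regions contained in $\Omega$. Its \textit{residual set} is
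\[
\mathcal S=\Omega\setminus\bigcup_{i\in\N}D_i .
\]
When all the regions are round disks we speak of a \textit{disk packing}. This paper is about how small $\mathcal S$ can be.

For packings of an equilateral triangle by oppositely oriented equilateral triangles, Eggleston \cite{Eg} showed that the Sierpi\'nski gasket has the least dimension. The natural candidate for disks is the Apollonian gasket. Its Hausdorff dimension $\delta$ lies in $(1,2)$ by a theorem of Hirst \cite{Hi}, and the value $\delta=1.30568\ldots$ is now known rigorously to high precision \cite{VW}. Boyd \cite{Bo} proved that $\delta$ is also the \textit{exponent} of the Apollonian packing, that is, the exponent of convergence of the sequence of radii. Whether any disk packing does better is a problem going back to Melzak \cite{Me}; see \cite{Wi} for the version with exponents and \cite[Section 1]{MN} for the version with Hausdorff dimension.

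Larman \cite{La} obtained the lower bound $1.03$ for disk packings inside a square. Packings by convex bodies were studied by Megeney \cite{Meg} and by Maio and Ntalampekos \cite{MN}. Let us call $\mathcal P_\Omega$ a \textit{$k$-packing} if each $\partial D_i$ is a $C^2$ curve of curvature at least $k/\length(\partial D_i)$. Necessarily $k\leq2\pi$, and the $2\pi$-packings are exactly the disk packings. Set
\[
K(k)=\inf\dimh(\mathcal S\cap U),
\]
the infimum being over all $k$-packings and all open sets $U$ that meet the residual set. The main theorem of \cite{MN} states that $K(k)>1$ for every $k>0$. Our main result identifies $K(2\pi)$.

\begin{theorem}\label{theorem:main}
Let $\mathcal S$ be the residual set of a disk packing inside an open set $\Omega\subset\R^2$, and let $U$ be an open set that meets $\mathcal S$. Then
\[
\mathscr H^\delta(\mathcal S\cap U)>0 .
\]
In particular $\dimh(\mathcal S\cap U)\geq\delta$, and $K(2\pi)=\delta$.
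\end{theorem}

The statement for exponents follows, with divergence at the endpoint.

\begin{corollary}\label{corollary:exponent}
If the residual set of a disk packing is non-empty and has area zero, then the radii $r_i$ of the disks satisfy $\sum_i r_i^\delta=\infty$.
\end{corollary}

Douba, Sambarino, and Vargas Pallete \cite{DSV} conjecture that $\delta$ is the infimum of the dimensions of the limit sets of convex cocompact acylindrical hyperbolic $3$-manifolds. Theorem \ref{theorem:main} gives the conjectured lower bound when the convex core has totally geodesic boundary. It does not address the general case.

The proof takes place in hyperbolic space $\Hy$, where each disk bounds a half-space. We write the ground state of the Apollonian group as a function $F(y_1,y_2,y_3)$ of the hyperbolic sines of the distances to the three nearest half-spaces. Given any other disk packing, we insert its three smallest distances, suitably truncated, into the same function $F$. The resulting bounded function $u$ satisfies $\Delta u+\delta(2-\delta)u\geq0$, and the maximum principle turns this into a lower bound for the Hausdorff content of $\mathcal S$. This is carried out in Section \ref{section:proof_main}. The differential inequality holds because the mixed second derivatives of $F$ are non-positive. Proving this, in Section \ref{section:eigenfunction}, is the heart of the paper. The only numerical information that we use is $1<\delta<2$.

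Comparison with a regular model through the nearest few objects is the idea of Rogers' simplex bound \cite{Ro}. Miyamoto's inequality \cite{Mi} between volume and boundary area, for which the Apollonian configuration is also extremal, is a close relative of our theorem. Mixed derivatives play the same role here as in Slepian's inequality \cite{Sl}.

We have two results for general curves. The first one, proved in Section \ref{section:stability}, shows that the sharp bound is stable.

\begin{theorem}\label{theorem:stability}
We have $K(k)\to\delta$ as $k\to2\pi$.
\end{theorem}

The second one gives the order of $K(k)-1$ for all $k$.

\begin{theorem}\label{theorem:order}
There are absolute constants $c,C>0$ such that for $0<k\leq2\pi$ we have
\[
\frac{c}{\log(10/k)}\leq K(k)-1\leq\frac{C}{\log(10/k)} .
\]
\end{theorem}

This is proved in Section \ref{section:order}. The lower bound is a quantitative form of the slicing argument of \cite{Eg,La,MN}, and the upper bound is a construction. Two questions remain open.

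\begin{question}
What is the exact value of $K(k)$ for $k<2\pi$? Does $(K(k)-1)\log(1/k)$ converge as $k\to0$?
\end{question}

\begin{question}
Does the Apollonian sphere packing have the least dimension among packings by balls in $\R^3$?
\end{question}

\section{Preliminaries}\label{section:preliminaries}

The letters $c,C$ denote positive constants, which may change from line to line and are absolute unless we indicate otherwise. We write $a\asymp b$ if $cb\leq a\leq Cb$. The Hausdorff content $\mathscr H^s_\infty(E)$ is the infimum of $\sum_j\diam(U_j)^s$ over all countable covers of $E$. All our lower bounds are local, so in proving them we may replace $U$ by $U\cap\Omega$ and then take $\Omega=\C$.

\subsection{Disks and hyperbolic space}
We use the upper half-space model, with points $x=(\zeta,t)\in\C\times(0,\infty)$. The symbols $\nabla,\Delta$ refer to the hyperbolic metric, and $|x|$ is the Euclidean norm. A round open disk $D\subset\widehat\C$ bounds a half-space of $\Hy$. Let $y_D(x)$ be the hyperbolic sine of the signed distance from $x$ to the boundary plane of this half-space, taken negative inside. If $D=B(p,r)$, then
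\[
y_D(\zeta,t)=\frac{|\zeta-p|^2+t^2-r^2}{2rt}.
\]
In particular, for $\xi\notin D$ and $d=\dist(\xi,D)$,
\begin{equation}\label{eq:yD}
y_D(\xi,t)=\frac dt+\frac{d^2+t^2}{2rt}.
\end{equation}
This also holds for half-planes, with $r=\infty$.

In the hyperboloid model $y_D$ is a linear function. The four-dimensional space $V$ of linear functions carries the Lorentz product $\langle\cdot,\cdot\rangle$, and we have the standard identities
\begin{equation}\label{eq:linear}
\Delta a=3a,\qquad \nabla a\cdot\nabla b=\langle a,b\rangle+ab\qquad(a,b\in V).
\end{equation}
Moreover $\langle y_D,y_D\rangle=1$, and $\langle y_D,y_{D'}\rangle\leq-1$ for disjoint disks, with equality if they are tangent.

By a \textit{disk family} we mean a finite or countable collection of disjoint open disks and half-planes in $\C$ that does not consist of two complementary half-planes. Put $q=y_1y_2+y_1y_3+y_2y_3$ and $q_i=\partial q/\partial y_i$.

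\begin{lemma}\label{lemma:descartes}
Let $y_1,\dots,y_m$ be the functions $y_D$ of distinct members of a disk family. The following hold everywhere in $\Hy$.
\begin{enumerate}[\upshape(i)]
\item $y_i+y_j>0$ for $i\neq j$.
\item If $c_i\geq0$ and $(\sum c_i)^2-2\sum c_i^2=4$, then $\sum c_iy_i\geq2$.
\item If $m\geq 3$, then $q\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because the closed half-spaces are disjoint. For constants $c_i\geq0$, \eqref{eq:linear} gives
\[
0\leq\Big|\nabla\sum c_iy_i\Big|^2\leq2\sum c_i^2-\Big(\sum c_i\Big)^2+\Big(\sum c_iy_i\Big)^2 .
\]
In (ii) this says $|\sum c_iy_i|\geq2$. Taking instead $m=3$ and $c_i=q_i$ at a given point, we get $q^2\geq q$. On the plane $y_1=0$ all other $y_i$ are positive, so (ii) and (iii) follow from the connectedness of $\Hy$.
\end{proof}

\subsection{Subsolutions}
Set $\lambda=\delta(2-\delta)$. A continuous function $h$ is a \textit{solution} if $(\Delta+\lambda)h=0$ and a \textit{subsolution} if $(\Delta+\lambda)h\geq0$, in the sense of distributions. If $h$ is a subsolution and $v$ is a positive solution, then $\operatorname{div}(v^2\nabla(h/v))\geq0$, so $h/v$ obeys the maximum principle.

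One positive solution is $t^{2-\delta}$. Another is $f(y_D)$, where
\[
f(\sinh\rho)=\frac{e^{(1-\delta)\rho}}{\cosh\rho}.
\]
Indeed, on functions of the signed distance $\rho$ to a plane we have $\Delta h=(h\cosh\rho)''/\cosh\rho-h$. Note that $f(0)=1$ and $f(y)\leq y^{-\delta}$ for $y>0$.

\begin{lemma}\label{lemma:cover}
Let $E\subset\widehat\C$ be a compact set containing $\infty$. Let $u\geq0$ be a bounded subsolution in $\Hy$ with $u=O(t^\delta)$ near each point of $\C\setminus E$. If the round open disks $B_0,\dots,B_p\subset\widehat\C$ cover $E$, then
\[
u\leq\|u\|_\infty\sum_jf(y_{B_j})\quad\text{on }G=\{y_{B_j}>0\text{ for all }j\}.
\]
\end{lemma}

\begin{proof}
Let $v$ be the right-hand side. The set $G$ is bounded in the Euclidean metric. At its boundary points with $t>0$ some $y_{B_j}$ vanishes, so $u\leq v$. Its boundary points with $t=0$ lie outside $E$, and there $u/t^{2-\delta}\to0$ because $\delta>1$. Now apply the maximum principle to $(u-v)/t^{2-\delta}$.
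\end{proof}

\subsection{Curves with a curvature bound}
The following facts are needed only in the last two sections. Let $D$ be a region of a $k$-packing, with perimeter $\ell$. Then $D$ is strictly convex, and by \cite[Lemma 2.2]{MN}:
\begin{enumerate}[(C1)]
\item for $p,p'\in\partial D$, the distance from $p$ to the tangent line at $p'$ is at least $k|p-p'|^2/(2\pi\ell)$;
\item the projection of $D$ to any line has length at least $k\ell/(8\pi)$.
\end{enumerate}
By (C2) and convexity, $\area(D)\geq c(k\ell)^2$. Shrinking $D$ by the factor $r/\ell$ about one of its points and comparing areas, we obtain:
\begin{enumerate}[(C3)]
\item for $r\leq R$, a ball of radius $R$ meets at most $C(R/(kr))^2$ regions of perimeter at least $r$.
\end{enumerate}

\section{The Apollonian eigenfunction}\label{section:eigenfunction}

\subsection{Initial setup and definition of the function $F$}
Write $\zeta=X+iY$. The four mutually tangent disks $\{Y<-\frac12\}$, $\{Y>\frac12\}$, $B(0,\frac12)$, $B(1,\frac12)$ have the functions
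\[
y_1=\frac{\frac12+Y}t,\quad y_2=\frac{\frac12-Y}t,\quad y_3=\frac{|x|^2-\frac14}t,\quad y_4=y_3+\frac{1-2X}t .
\]
We set
\[
\sigma=y_1+y_2=\frac1t,\qquad z_i=\frac12\sum_{j=1}^4y_j-y_i,\qquad z=z_4=\frac Xt .
\]
Then $z_i=q_i-z$ for $i\leq3$, and
\begin{equation}\label{eq:descartes}
z^2=q-1,\qquad \sum_{i=1}^4z_iy_i=2,\qquad\Big(\sum_{i=1}^4z_i\Big)^2-2\sum_{i=1}^4z_i^2=4 .
\end{equation}
Also $\langle z_i,y_i\rangle=-2$ and $\langle z_i,y_j\rangle=0$ for $j\neq i$.

Let $a_i=y_{i+1}-y_i$ for $i\leq3$ and $a_4=2z$; note that $a_3=\sigma-2z$. We have $\langle a_i,a_i\rangle=4$, $\langle a_1,a_2\rangle=\langle a_2,a_3\rangle=-2$, $\langle a_3,a_4\rangle=-4$, and the other products vanish. Hence the reflections $s_i$ in the planes $a_i=0$ generate a discrete group $\Gamma$ with fundamental chamber
\[
\Ch=\{a_1,\dots,a_4\geq0\}=\{Y\leq0,\ X^2+(Y+\tfrac12)^2+t^2\geq1,\ 0\leq X\leq\tfrac12\}.
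\]
Its walls are $W_i=\Ch\cap\{a_i=0\}$. The walls $W_3$ and $W_4$ are disjoint, and the stabilizer of $x\in\Ch$ is generated by the $s_i$ with $x\in W_i$. For $i\leq3$ the reflection $s_i$ exchanges $y_i$ and $y_{i+1}$, while $s_4$ fixes $y_1,y_2,y_3$. In $\Ch$ we have
\begin{equation}\label{eq:sizes}
0\leq z\leq z_3\leq z_2\leq z_1\leq2y_3,\qquad z_3\leq\sigma\leq q_2\leq q_1\leq2y_3 .
\end{equation}

The group $\Gamma$ contains the Apollonian group with finite index. It is geometrically finite and its limit set is the Apollonian gasket generated by our four disks. Since $\delta>1$, theorems of Sullivan \cite{Su1,Su2} (see also \cite{KO}) give the following. The bottom of the spectrum of $-\Delta$ on $L^2(\Gamma\backslash\Hy)=L^2(\Ch)$ is $\lambda$. It is a simple eigenvalue, with $\Gamma$-invariant eigenfunction
\begin{equation}\label{eq:poisson}
\phi(x)=\int_{\C}\left(\frac{t}{|x-\xi|^2}\right)^{\delta}d\nu(\xi).
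\end{equation}
Here $\nu$ is the Patterson--Sullivan measure, which has no atom at $\infty$, in its Euclidean normalization. It is non-zero, locally finite, supported in the strip $|\operatorname{Im}\xi|\leq\frac12$, and invariant under $\xi\mapsto\xi+1$ and $\xi\mapsto-\bar\xi$.

The map $(y_1,y_2,y_3)$ identifies $\{X\geq0\}$ with $\{\sigma>0,\ q\geq1\}\subset\R^3$, with inverse given by $t=1/\sigma$, $Y=y_1/\sigma-\frac12$, $X^2=(q-1)/\sigma^2$. As $\phi$ is real-analytic and even in $X$, we have on all of $\Hy$
\[
\phi=F(y_1,y_2,y_3),
\]
where $F$ is symmetric and real-analytic up to and including $q=1$. Subscripts on $F$ denote partial derivatives. By \eqref{eq:linear}, $\Delta$ acts on functions of $y_1,y_2,y_3$ as
\[
L=\sum_i(y_i^2+1)\partial_i^2+2\sum_{i<j}(y_iy_j-1)\partial_i\partial_j+3\sum_iy_i\partial_i .
\]
In these coordinates the condition $X\leq\frac12$ reads $y_3\leq b_3(y_1,y_2)$, where
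\[
b_3(y_1,y_2)=\frac{(y_1-y_2)^2+4}{4(y_1+y_2)} .
\]

\begin{lemma}\label{lemma:bounds}
The following estimates hold in $\Ch$.
\begin{enumerate}[\upshape(i)]
\item $\phi\leq C(1+|y_1|)^{-\delta}$, and $\phi\asymp\sigma^{\delta-1}$ where $y_1\geq0$.
\item $|\partial_1^i\partial_2^j\partial_3^lF|\leq C\sigma^{-i-j}y_3^{-l}\phi$ for $i+j+l\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point $x\in\Ch$ has Euclidean distance at least $1/\sqrt2$ from the strip, so $|x-\xi|\asymp|x|+|\xi|$ on the support of $\nu$. The periodicity of $\nu$ gives $\phi\asymp t^\delta|x|^{1-2\delta}$. This implies (i), because $1+|y_1|\leq C|x|/t$, and $|x|\asymp t$ where $y_1\geq0$.

For (ii), note that $y_3/\sigma=|x|^2-\frac14\asymp|x|^2$. Perturb $y_1,y_2$ by complex numbers of modulus at most $\varepsilon\sigma$, and $y_3$ by one of modulus at most $\varepsilon y_3$. Then $t$, $Y$, and $X^2$ change by $O(\varepsilon t)$, $O(\varepsilon|x|)$, and $O(\varepsilon|x|^2)$, respectively. For a suitable choice of the sign of $X$, which does not affect the integral, the integrand in \eqref{eq:poisson} changes by a factor $1+O(\sqrt\varepsilon)$. Thus, for a small absolute $\varepsilon$, the function $F$ is holomorphic and bounded by $2\phi(x)$ in this polydisk. Cauchy's estimates give (ii).
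\end{proof}

We will use the next lemma three times.

\begin{lemma}\label{lemma:liouville}
Let $h_1,\dots,h_m$ be smooth functions on $\Hy$, each a subsolution where it is positive, and let $h=\max\{0,h_1,\dots,h_m\}$ on $\Ch$. Suppose that $h\leq C\phi$ and that $h$ vanishes somewhere. Suppose also that for each $x\in\Ch$ with $h(x)>0$ there is $j$ such that $h_j(x)=h(x)$ and $h_j\circ g\in\{h_1,\dots,h_m\}$ for all $g$ in the stabilizer of $x$. Then $h\equiv0$.
\end{lemma}

\begin{proof}
Extend $h$ to a $\Gamma$-invariant, locally Lipschitz function. If $x$ and $j$ are as in the statement, then every point near $x$ has the form $gx'$ with $x'\in\Ch$ and $gx=x$, so $h_j\leq h$ near $x$. Thus at every point $h$ is touched from below by a smooth subsolution (by $0$ where $h=0$). It follows that $w=h/\phi$ satisfies the comparison principle for the operator $\operatorname{div}(\phi^2\nabla\,\cdot\,)$, and hence $\operatorname{div}(\phi^2\nabla w)\geq0$ weakly. Testing with $\chi^2w$, where $\chi$ is a cutoff function on $\Gamma\backslash\Hy$, gives
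\[
\int_{\Ch}\chi^2\phi^2|\nabla w|^2\leq4\int_{\Ch}h^2|\nabla\chi|^2\leq C\|\nabla\chi\|_\infty^2\int_{\Ch}\phi^2 .
\]
Letting $\chi\to1$ with $\|\nabla\chi\|_\infty\to0$ shows that $w$ is constant, hence zero.
\end{proof}

\subsection{First-order inequalities}
For $a,b\in V$ the vector field $J_{a\wedge b}=a\nabla b-b\nabla a$ is a Killing field. By linearity this defines $J_A$ for $A\in\Lambda^2V$. These fields commute with $\Delta$, and $(J_Ah)\circ g=J_{g^*A}(h\circ g)$ for every isometry $g$. Set
\[
d_1=F_1-F_2,\quad d_2=F_2-F_3,\quad d_3=F_3,\quad d_4=0 .
\]
Since $J_{a\wedge b}\,y=a\langle b,y\rangle-b\langle a,y\rangle$ for $y\in V$, and $\sum_{l\leq3}\langle a_i,y_l\rangle F_l=-2d_i$, we have
\begin{equation}\label{eq:killing}
J_{a_i\wedge a_j}\phi=2(a_jd_i-a_id_j).
\end{equation}
The same formula holds for any function of $y_1,y_2,y_3$ in place of $F$.

\begin{lemma}\label{lemma:first}
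In $\Ch$ we have $a_jd_i\geq a_id_j$ for $i<j$. In particular, $F_1\geq F_2\geq F_3\geq0$ in $\Ch$.
\end{lemma}

The positivity of the operators $1+s_l^*$ below is of the kind familiar from $W$-graphs \cite{KL}. For the use of Brownian motion to prove monotonicity of Neumann eigenfunctions, compare \cite{BB}.

\begin{proof}
Let $\mathcal K\subset\Lambda^2V$ be the convex cone spanned by the $a_i\wedge a_j$ with $i<j$. We must show that $J_A\phi\geq0$ in $\Ch$ for $A\in\mathcal K$. We first check that
\begin{equation}\label{eq:cone}
(1+s_l^*)\mathcal K\subset\mathcal K,\qquad l=1,\dots,4 .
\end{equation}
We have $s_l^*a_l=-a_l$, and $s_l^*a_i=a_i+m_{li}a_l$ for $i\neq l$, where $m_{li}=-\frac12\langle a_l,a_i\rangle$ is non-negative and vanishes unless $|l-i|=1$. Thus $(1+s_l^*)(a_i\wedge a_j)$ is zero if $l\in\{i,j\}$, and otherwise equals
\[
2a_i\wedge a_j+m_{li}\,a_l\wedge a_j+m_{lj}\,a_i\wedge a_l .
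\]
In the latter case $m_{li}\neq0$ forces $l<j$, and $m_{lj}\neq0$ forces $i<l$. This proves \eqref{eq:cone}.

Let $\psi$ be a smooth non-decreasing function that vanishes exactly on $(-\infty,0]$, and let $h_0$ be the $\Gamma$-invariant function equal to $\psi(y_1)$ on $\Ch$. The set $\Ch\cap\{y_1\geq0\}$ has finite volume and $y_1$ is bounded on it. Hence $h_0$ is bounded, Lipschitz, and in $L^2(\Ch)$. By \eqref{eq:killing}, $J_Ah_0\geq0$ in the interior of $\Ch$ for all $A\in\mathcal K$. We claim that the same is true of $h_T=e^{T\Delta}h_0$ for $T>0$.

Let $(x_\tau)$ be Brownian motion with generator $\Delta$, started at an interior point $x$ of $\Ch$. Isometries commute with $e^{T\Delta}$, so
\[
J_Ah_T(x)=\mathbb E\,[J_Ah_0(x_T)].
\]
Differentiation under the expectation is justified because $|J_A|$ grows at most exponentially with the distance, while the heat kernel has Gaussian decay. Let $\bar x_\tau$ be the point of $\Ch$ in the orbit of $x_\tau$. Let $\tau_1$ be the first time at which $\bar x$ hits a wall, say $W_{i_1}$, and let $\tau_{l+1}$ be the first time after $\tau_l$ at which it hits a wall $W_{i_{l+1}}\neq W_{i_l}$. Almost surely the path avoids the $\Gamma$-images of the edges of $\Ch$, which have codimension $2$. So the $i_l$ are well defined, and the number $n$ of times $\tau_l<T$ is finite.

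If $g\Ch$ is the chamber visited just before $\tau_l$, then the path stays in $g\Ch\cup gs_{i_l}\Ch$ until $\tau_{l+1}$. Recording which of the two it occupies just before $\min\{\tau_{l+1},T\}$, we get
\[
x_T=s_{i_1}^{e_1}\cdots s_{i_n}^{e_n}\,\bar x_T,\qquad e_l\in\{0,1\}.
\]
Reflect the part of the path after $\tau_l$ in the mirror of $\Gamma$ through $x_{\tau_l}$. By the strong Markov property this preserves the law of the path. It leaves $\bar x$ unchanged, and it changes $e_l$ and no other exponent. Hence, given $\bar x$, the vector $(e_1,\dots,e_n)$ is uniformly distributed, and
\[
J_Ah_T(x)=\mathbb E\,[J_{A'}h_0(\bar x_T)],\qquad A'=\frac{1+s_{i_n}^*}2\cdots\frac{1+s_{i_1}^*}2\,A .
\]
By \eqref{eq:cone} we have $A'\in\mathcal K$, which proves the claim.

By the spectral theorem, $e^{\lambda T}h_T$ converges in $L^2(\Ch)$ to a positive multiple of $\phi$ as $T\to\infty$. The inequalities pass to the limit in the sense of distributions. The last assertion is the case $j=4$.
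\end{proof}

We record the consequences on two walls. On $W_2$ the non-negative functions $d_2$ and $a_3d_2-a_2d_3$ vanish, and $\partial_3$ points into $\Ch$. Together with the symmetry of $F$ this gives
\begin{equation}\label{eq:wall2}
F_{12}=F_{13},\qquad F_{23}\geq F_{33},\qquad a_3(F_{23}-F_{33})\geq F_3\qquad\text{on }W_2 .
\end{equation}
On $W_3$ we have $0=\nabla a_3\cdot\nabla\phi=-2F_3$, by invariance under $s_3$. This wall is the graph $y_3=b_3$, the chamber lies below it, and $\partial_ib_3=-z_i/\sigma$ on it. Therefore
\begin{equation}\label{eq:wall3}
F_3=0,\qquad F_{33}\leq0,\qquad\sigma F_{i3}=z_iF_{33}\leq0\quad(i=1,2)\qquad\text{on }W_3 .
\end{equation}

\subsection{Second-order inequalities}
Consider the Killing fields $P_{ij}=\frac12J_{z_i\wedge z_j}$. They satisfy $P_{ij}y_i=z_j$ and $P_{ij}y_j=-z_i$, and they annihilate the other two functions $y_l$.

\begin{lemma}\label{lemma:six}
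If $\{i,j,l,m\}=\{1,2,3,4\}$, $i<j$, and $l<m$, then $P_{ij}P_{lm}\phi\leq0$ in $\Ch$.
\end{lemma}

\begin{proof}
These six functions are solutions. For $\{i,j,l\}=\{1,2,3\}$ with $i<j$ we have $P_{l4}\phi=zF_l$ and $P_{ij}\phi=z_jF_i-z_iF_j$, so
\begin{equation}\label{eq:six}
\begin{aligned}
P_{ij}P_{l4}\phi&=z(z_jF_{il}-z_iF_{jl})-\tfrac12(y_j-y_i)F_l,\\
P_{l4}P_{ij}\phi&=z(z_jF_{il}-z_iF_{jl})-\tfrac12(y_4-y_l)(F_i-F_j).
\end{aligned}
\end{equation}
By Lemma \ref{lemma:first}, both are at most $z(z_jF_{il}-z_iF_{jl})$ in $\Ch$. This expression vanishes on $W_4$, and it is at most $C\phi$ by \eqref{eq:sizes} and Lemma \ref{lemma:bounds} (ii).

It remains to verify the last hypothesis of Lemma \ref{lemma:liouville}. Suppose that one of the six functions, $P_{ij}P_{lm}\phi$, is positive at $x\in\Ch$. Then $x\notin W_4$, so the stabilizer of $x$ consists of permutations of the indices that preserve the values $y_1\leq\dots\leq y_4$ at $x$. The function is odd under the transpositions $(i\,j)$ and $(l\,m)$, so $y_i<y_j$ and $y_l<y_m$ at $x$. Hence these permutations preserve the order of both pairs, and they map the function to one of the six.
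\end{proof}

\begin{lemma}\label{lemma:wall}
On $W_3$ we have $\sigma^2F_{12}\leq z_1z_2F_{33}$.
\end{lemma}

\begin{proof}
For $i=1,2$ consider the following Killing fields, written as they act on functions of $y_1,y_2,y_3$:
\begin{gather*}
E_i=P_{i4}+P_{i3}=\sigma\partial_i-z_i\partial_3,\qquad O_i=P_{i4}-P_{i3}=z_i\partial_3-a_3\partial_i,\\
P=P_{34}=z\partial_3 .
\end{gather*}
We define two solutions by
\[
Z_3=(E_1-1)E_2\phi+(P-O_1-O_2)P\phi,\qquad Z_4=(E_1-P-1)(E_2-P)\phi .
\]
We have $E_1\sigma=\sigma$, $E_1z_2=\frac\sigma2-z_1$, $Pz=\frac\sigma2$, $(O_1+O_2)z=2y_3$, $z_1+z_2=y_3+y_4$, and $E_i-P=\sigma\partial_i-q_i\partial_3$. These give
\begin{align*}
Z_3&=\sigma^2F_{12}-(\sigma z_2-za_3)F_{13}-(\sigma z_1-za_3)F_{23}+(z_1-z)(z_2-z)F_{33}+a_3F_3,\\
Z_4&=\sigma^2F_{12}-\sigma q_2F_{13}-\sigma q_1F_{23}+q_1q_2F_{33}+2y_3F_3 .
\end{align*}
The formulas show that both functions are invariant under $s_1$ and that $Z_4$ is invariant under $s_4$. Under $s_3$ the fields $E_i$ are even and $O_i,P$ are odd, so $Z_3$ is invariant under $s_3$. By \eqref{eq:sizes} and Lemma \ref{lemma:bounds} (ii), $|Z_3|+|Z_4|\leq C\phi$ in $\Ch$. We now examine three walls.

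On $W_2$ we have $q_1=2y_3$, $q_2=\sigma$, $z_2=\sigma-z$, and $F_{12}=F_{13}$. Using \eqref{eq:six} we find
\begin{align*}
Z_3&=2P_{12}P_{34}\phi-(y_4-y_1)\big(a_3(F_{23}-F_{33})-F_3\big),\\
Z_4&=-2y_3\big(\sigma(F_{23}-F_{33})-F_3\big).
\end{align*}
Both are non-positive, by Lemma \ref{lemma:six}, \eqref{eq:wall2}, and $\sigma\geq a_3$.

On $W_4$ we have $z=0$, $z_i=q_i$, and $a_3=\sigma$, so
\[
Z_3=Z_4-(2y_3-\sigma)F_3\leq Z_4 .
\]

On $W_3$, put $M=\sigma^2F_{12}-z_1z_2F_{33}$. By \eqref{eq:wall3} and $q_i=z_i+z$,
\begin{equation}\label{eq:sandwich}
Z_4=M+z^2F_{33}\leq M\leq M-z(z_1+z_2-z)F_{33}=Z_3 .
\end{equation}

Let $h=\max\{0,Z_3,Z_4\}$ on $\Ch$. It vanishes on $W_2$. At a point where $h>0$, the maximum is attained by $Z_3$ if the point lies on $W_3$, and by $Z_4$ if it lies on $W_4$. Since these walls are disjoint, in all cases it is attained by a function that is invariant under the stabilizer of the point. Lemma \ref{lemma:liouville} gives $h\equiv0$, and then \eqref{eq:sandwich} gives $M\leq0$.
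\end{proof}

\begin{lemma}\label{lemma:mixed}
In $\Ch$ we have $F_{ij}\leq0$ for $i\neq j$.
\end{lemma}

\begin{proof}
Let $\mathcal E=\sum_{l\leq3}y_l\partial_l$. Then $\partial_iL=(L+2\mathcal E+3)\partial_i$, so differentiating $(L+\lambda)F=0$ twice gives $(L+4\mathcal E+8+\lambda)F_{ij}=0$. Since $\langle z,z\rangle=1$ and $\langle z,y_l\rangle=0$ for $l\leq3$, \eqref{eq:linear} yields $\Delta z^2=8z^2+2$ and $\nabla z^2\cdot\nabla F_{ij}=2z^2\mathcal EF_{ij}$. Hence
\[
(\Delta+\lambda)(z^2F_{ij})=2F_{ij}.
\]
So the three functions $z^2F_{ij}$, $i<j$, are subsolutions where they are positive. They are at most $C\phi$ in $\Ch$ and vanish on $W_4$. They are non-positive on $W_3$, by \eqref{eq:wall3} and Lemma \ref{lemma:wall}. Finally, they are permuted by $s_1$ and $s_2$. Lemma \ref{lemma:liouville} completes the proof.
\end{proof}

\section{Proof of main theorem}\label{section:proof_main}

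Throughout this section we fix a disk family, with residual set $\mathcal S\subset\C$.

\subsection{Definition of the function $u$}
For $x\in\Hy$ let $\eta_1(x)\leq\eta_2(x)\leq\cdots$ be the numbers $y_D(x)$ in increasing order, padded with $+\infty$ if the family is finite. On a compact set only finitely many $y_D$ go below any given level, since the corresponding disks have spherical area bounded below. So the finite $\eta_j$ are well defined and locally Lipschitz.

Besides $b_3$ we use the thresholds
\[
b_1=\frac1{\sqrt2},\qquad b_2(y_1)=\frac2{\sqrt3}\sqrt{1+y_1^2}-y_1 .
\]
For $y_1+y_2>0$, the differences $y_2-b_3(y_1,y_2)$ and $y_2-b_2(y_1)$ have the same sign. The function $b_2$ decreases on $(-\infty,b_1]$, and $b_2(b_1)=b_1$. We define
\[
\hat\eta_1=\min\{\eta_1,b_1\},\quad\hat\eta_2=\min\{\eta_2,b_2(\hat\eta_1)\},\quad\hat\eta_3=\min\{\eta_3,b_3(\hat\eta_1,\hat\eta_2)\}.
\]
Once one coordinate reaches its threshold, so do the later ones. Let $m$ be the number of coordinates that are strictly below their thresholds. For $m=0,1,2,3$ the triple $\hat\eta$ equals, respectively,
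\[
(b_1,b_1,b_1),\quad(\eta_1,b_2(\eta_1),b_2(\eta_1)),\quad(\eta_1,\eta_2,b_3(\eta_1,\eta_2)),\quad(\eta_1,\eta_2,\eta_3).
\]
Regard $\Ch$ as a subset of $\R^3$ through $y_1,y_2,y_3$. Then $\hat\eta\in W_3$ if $m\leq2$, and $\hat\eta\in\Ch$ if $m=3$, by Lemma \ref{lemma:descartes} (i) and (iii). So we may define
\[
u=F(\hat\eta_1,\hat\eta_2,\hat\eta_3).
\]
In the four cases $u=F^{(m)}(\eta_1,\dots,\eta_m)$, where $F^{(0)}$ is a positive constant,
\[
F^{(1)}(y_1)=F(y_1,b_2,b_2),\qquad F^{(2)}(y_1,y_2)=F(y_1,y_2,b_3),\qquad F^{(3)}=F .
\]

\subsection{The function $u$ is a subsolution}
For distinct members $D,D',D''$ of the family, none of the real-analytic functions
\[
y_D-y_{D'},\quad y_D-b_1,\quad y_D-b_2(y_{D'}),\quad y_D-b_3(y_{D'},y_{D''})
\]
vanishes identically, since each is negative where $y_D<0$. So almost every point has a neighborhood in which $m$ is constant and
\begin{equation}\label{eq:local}
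u=F^{(m)}(y_{D_1},\dots,y_{D_m}),\qquad y_{D_1}<\dots<y_{D_m},
\end{equation}
for fixed disks $D_1,\dots,D_m$.

\begin{claim}\label{claim:regular}
The gradient of $u$ is locally Lipschitz.
\end{claim}

If the $j$-th coordinate reaches its threshold, then $F_j(\hat\eta)=0$, by \eqref{eq:wall3} and the symmetry of $F$. Hence almost everywhere $\nabla u=\sum_D\omega_D\nabla y_D$, where $\omega_D=F_j(\hat\eta)$ if $y_D=\eta_j$ with $j\leq3$, and $\omega_D=0$ if $y_D\geq\eta_4$. Each of these formulas is locally Lipschitz on a closed set, so it suffices to check that they agree when there are ties.

If $\eta_j=\eta_{j+1}$ with $j\leq2$, then $\hat\eta_j=\hat\eta_{j+1}$, and $F_j(\hat\eta)=F_{j+1}(\hat\eta)$ by symmetry. If $\eta_3=\eta_4<\infty$, we need $F_3(\hat\eta)=0$, which holds unless $m=3$. Suppose that $m=3$, so that $\eta_3=\eta_4<b_3(\eta_1,\eta_2)$. Let $x'\in W_3$ be the point with $(y_1,\dots,y_4)=(\eta_1,\eta_2,b_3,b_3)$, and let $c_i=z_i(x')>0$. By \eqref{eq:descartes} these numbers are admissible in Lemma \ref{lemma:descartes} (ii), and $\sum c_i\eta_i<\sum c_iy_i(x')=2$. This contradiction proves the claim.

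\begin{claim}\label{claim:signs}
At the arguments occurring in \eqref{eq:local}, we have $(L+\lambda)F^{(m)}\geq0$ and $F^{(m)}_{ij}\leq0$ for $i\neq j$.
\end{claim}

This is trivial for $m=0$, and for $m=3$ it follows from Lemma \ref{lemma:mixed}. By \eqref{eq:wall3} and Lemma \ref{lemma:wall},
\[
F^{(2)}_i=F_i,\qquad F^{(2)}_{12}=F_{12}-\sigma^{-2}z_1z_2F_{33}\leq0,
\]
where the right-hand sides are evaluated on $W_3$. It remains to prove the first inequality for $m=1,2$. Starting from a point of $\Ch$, increase $y_3$ to $b_3$, and then increase $y_2$ to $b_2$ along $W_3$. By Lemma \ref{lemma:first} this shows that $F\leq F^{(2)}\leq F^{(1)}$ in $\Ch$. Let $x'\in\Ch$ be the point with coordinates $\hat\eta$. Its stabilizer is generated by $s_{m+1},\dots,s_3$, which fix $y_1,\dots,y_m$. Hence the function $F^{(m)}(y_1,\dots,y_m)-\phi$ is non-negative in a full neighborhood of $x'$ in $\Hy$, and it vanishes at $x'$. Its Laplacian at $x'$ is therefore non-negative, that is, $LF^{(m)}\geq-\lambda F^{(m)}$. As $LF^{(m)}$ depends only on $y_1,\dots,y_m$, the claim follows.

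\medskip

Now we apply \eqref{eq:linear} to \eqref{eq:local}. Almost everywhere,
\[
(\Delta+\lambda)u=(L+\lambda)F^{(m)}+2\sum_{i<j\leq m}\big(\langle y_{D_i},y_{D_j}\rangle+1\big)F^{(m)}_{ij}\geq0,
\]
by Claim \ref{claim:signs} and the disjointness of the disks. By Claim \ref{claim:regular} this holds in the sense of distributions, so $u$ is a subsolution.

\subsection{Main estimate}

\begin{lemma}\label{lemma:main_estimate}
There is an absolute constant $c>0$ such that for every disk family, every $\xi\in\mathcal S$, and $0<t\leq R/2$,
\[
c\min\{1,\eta_2(\xi,t)\}^{\delta-1}\leq(t/R)^\delta+t^{-\delta}\mathscr H^\delta_\infty\big(\mathcal S\cap\br B(\xi,R)\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:bounds} (i), $u\leq C$. Near a point of a disk $D$ of the family, $-y_D$ is comparable to $1/t$, so the same lemma gives $u=O(t^\delta)$ there. At $x=(\xi,t)$ we have $\hat\eta_1\geq0$ and $\hat\eta_2\geq\min\{\eta_2,b_1\}$, so $u(x)\geq c\min\{1,\eta_2(x)\}^{\delta-1}$.

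Cover the compact set $\mathcal S\cap\br B(\xi,R)$ by open disks $B_1,\dots,B_p$ of radii $r_j$. It suffices to show that
\[
u(x)\leq C(t/R)^\delta+C\sum_{j=1}^p(r_j/t)^\delta .
\]
This is trivial if some $r_j>t/2$. Otherwise $y_{B_j}(x)\geq3t/(8r_j)$ for $j\geq1$, and $B_0=\widehat\C\setminus\br B(\xi,R)$ satisfies $y_{B_0}(x)\geq3R/(8t)$. The inequality now follows from Lemma \ref{lemma:cover}, with $E=\mathcal S\cup\{\infty\}$, and the bound $f(y)\leq y^{-\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Choose $\xi\in\mathcal S$ and $R>0$ with $\br B(\xi,R)\subset U$. The disks that meet $B(\xi,1)$ have radii bounded by some $R_0$, since only finitely many of them have radius larger than $1$. By \eqref{eq:yD}, $\eta_2(\xi,t)\geq\min\{1,t/(2R_0)\}$ for $t\leq1$. For small $t$ we have $c(t/(2R_0))^{\delta-1}>(t/R)^\delta$, so Lemma \ref{lemma:main_estimate} gives $\mathscr H^\delta_\infty(\mathcal S\cap U)>0$. The Apollonian packing shows that $K(2\pi)\leq\delta$.
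\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:exponent}]
Take a compact set $E\subset\mathcal S$ with $\mathscr H^\delta_\infty(E)>0$. For small $\varepsilon$ its $\varepsilon$-neighborhood lies in $\Omega$, and so has area at most $\sum_i\min\{\pi r_i^2,2\pi\varepsilon r_i\}$. Covering $E$ by balls centered at a maximal $2\varepsilon$-separated subset, we get
\[
\mathscr H^\delta_\infty(E)\leq C\sum_ir_i^\delta\min\{(r_i/\varepsilon)^{2-\delta},(\varepsilon/r_i)^{\delta-1}\}.
\]
If $\sum_ir_i^\delta$ were finite, the right-hand side would tend to $0$ with $\varepsilon$, by dominated convergence.
\end{proof}

\section{Proof of Theorem \ref{theorem:stability}}\label{section:stability}

The function $K$ is non-decreasing and $K(2\pi)=\delta$. So it suffices to find, for each $s\in(1,\delta)$, some $k<2\pi$ with $K(k)\geq s$. For a region $D$ of a $k$-packing and $\xi\notin D$, we define $y_D(\xi,t)$ by \eqref{eq:yD}, with $r=r_D=\length(\partial D)/(2\pi)$. A pair $(\xi,t)\in\mathcal S\times(0,\infty)$ is \textit{$\theta$-good} if $y_D(\xi,t)<\theta$ for at most one region $D$.

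We will use the following compactness property. Let $\mathcal P_n$ be $k_n$-packings whose residual sets $\mathcal S_n$ contain $0$, where $k_n\to2\pi$. Along an arc of length $l$ of a boundary curve of length $\ell$, the tangent turns by an angle between $k_nl/\ell$ and $k_nl/\ell+2\pi-k_n$. Moreover, the curves are uniformly chord-arc \cite[Theorem 2.3]{MN}. Hence any sequence of regions $D_n\in\mathcal P_n$ that meet a fixed ball and have $r_{D_n}$ bounded below has a subsequence converging, locally in the Hausdorff sense, to a disk or half-plane of radius $\lim r_{D_n}$. By (C3) and a diagonal argument, after passing to a subsequence of $\mathcal P_n$, these limits form a collection $\mathcal P$ of disjoint disks and half-planes, each of which is a limit along the whole subsequence. The functions $y_{D_n}$ converge accordingly. Every point of the residual set of $\mathcal P$ is a limit of points of $\mathcal S_n$, because a ball that misses $\mathcal S_n$ lies in a single region.

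\begin{claim}\label{claim:good}
Let $\theta=\frac12$ for a disk family, and $\theta=\frac14$ for a $k$-packing with $k$ close enough to $2\pi$. Then for all but countably many $\xi\in\mathcal S$ there are arbitrarily small $t$ such that $(\xi,t)$ is $\theta$-good.
\end{claim}

No three regions satisfy $y_D(\xi,t)<\theta$ at the same pair. For disk families this is Lemma \ref{lemma:descartes} (iii), and for $k$-packings it follows by scaling and compactness. If $(\xi,t)$ is not $\theta$-good for any $t<t_0$, then exactly two regions satisfy the inequality for each such $t$. By the connectedness of $(0,t_0)$ they do not depend on $t$, so $\xi$ lies on both boundaries by \eqref{eq:yD}. There are only countably many such points.

\begin{claim}\label{claim:children}
There are $A\geq2$, $k<2\pi$, and $\tau>0$ with the following property. For every $\frac14$-good pair $(\xi,t)$ of a $k$-packing there are finitely many $\frac14$-good pairs $(\xi_j,t_j)$ such that $\tau t\leq t_j\leq t/2$, $\sum_jt_j^s\geq t^s$, and the balls $\br B(\xi_j,3At_j)$ are disjoint and contained in $B(\xi,2At)$.
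\end{claim}

By Lemma \ref{lemma:main_estimate} we can fix $A$ so that $\mathscr H^\delta_\infty(\mathcal S\cap\br B(0,A))\geq c$ whenever $(0,1)$ is $\frac14$-good for a disk family. Suppose that the claim fails for packings $\mathcal P_n$ with $k_n\to2\pi$ and $\tau_n\to0$, at the normalized pair $(0,1)$. This pair is $\frac14$-good for the limit $\mathcal P$. In particular, $\mathcal P$ is not a pair of complementary half-planes, so it is a disk family.

Let $\rho>0$ be small. By Claim \ref{claim:good} and the $5r$-covering lemma, $\mathcal P$ has $\frac12$-good pairs $(\xi_j,t_j)$ with $|\xi_j|\leq A$ and $t_j<\rho$ such that the balls $\br B(\xi_j,3At_j)$ are disjoint and their fivefold enlargements cover all but countably many points of $\mathcal S\cap\br B(0,A)$. Thus $\sum_jt_j^s\geq c\rho^{s-\delta}>1$. We keep finitely many pairs for which the sum still exceeds $1$, and we approximate each $\xi_j$ by points $\xi_{j,n}\in\mathcal S_n$. A region with $y_D(\xi_{j,n},t_j)<\frac14$ has $r_D>t_j$ and meets $B(\xi_{j,n},t_j)$, so it survives in the limit. Hence the pairs $(\xi_{j,n},t_j)$ are $\frac14$-good for large $n$, and they have all the required properties. This is a contradiction.

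\medskip

Now let $k$ be as in both claims, and let $U$ meet the residual set $\mathcal S$ of a $k$-packing. Since $K(k)>1$, the set $\mathcal S\cap U$ is uncountable, so there is a $\frac14$-good pair $(\xi_0,t_0)$ with $\br B(\xi_0,2At_0)\subset U$. Iterating Claim \ref{claim:children} gives a tree of nested balls $\br B(\xi,2At)$, which defines a Cantor set $E\subset\mathcal S\cap U$. Distribute unit mass along the tree, in proportion to $t_j^s$ at each step. The ball of a pair $(\xi,t)$ receives mass at most $(t/t_0)^s$, and its children are at distance at least $\tau t$ from each other. Considering the smallest ball that contains it, we see that a subset of $E$ of diameter $d$ has mass at most $(d/(\tau t_0))^s$. Hence $\dimh E\geq s$. \qed

\section{Proof of Theorem \ref{theorem:order}}\label{section:order}

\begin{proof}[Proof of the lower bound]
Set $\beta=c_1k^3$ and $\gamma=c_2k^{19}$, where $c_1,c_2$ are small absolute constants chosen below, with $\gamma\leq\beta\leq\frac14$. Define $\alpha\in(0,1)$ by $\gamma^\alpha=\frac34$, so that $\alpha\geq c/\log(10/k)$. We show that $\dimh(\mathcal S\cap U)\geq1+\alpha$.

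Take an open square $Q$ that meets $\mathcal S$, with $\br Q\subset U$. If $Q$ contains no region, then $\mathcal S\cap Q$ has non-empty interior \cite[Section 3.1, Claim 2]{MN}. So we may assume that $Q=(0,1)^2$ contains a region $D_0$. Cover $\mathcal S\cap\br Q$ by finitely many open squares $Q_j$, parallel to $Q$, with sides $l_j\leq1$. We need a lower bound for $\sum_jl_j^{1+\alpha}$ that is independent of the cover. If the squares cover $D_0$, then $\area(D_0)$ is such a bound, so suppose that they do not. Let $\mathcal F$ be the family of regions that meet the compact set $\br Q\setminus\bigcup_jQ_j$. These regions are disjoint and cover that set, so $\mathcal F$ is finite. It contains $D_0$.

For $\mathcal G\subset\mathcal F$ define
\[
\Phi(\mathcal G)=\int_0^1\sum_I\length(I)^\alpha\,dX,
\]
where $I$ ranges over the \textit{gaps}, that is, the components of $(\{X\}\times(0,1))\setminus\bigcup_{D\in\mathcal G}D$. Let $\mathcal F_0$ consist of the members of $\mathcal F$ that are not contained in $Q$. Then $\Phi(\mathcal F_0)\geq\area(D_0)$. We add the other members of $\mathcal F$ one at a time, in order of decreasing perimeter, and we claim that $\Phi$ never decreases.

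Let $D$ be the region being added, and rescale so that its perimeter is $1$. A vertical chord of $D$, of length $w\leq\frac12$, splits a gap into two parts of lengths $g_1,g_2\geq0$. The integrand changes by
\[
g_1^\alpha+g_2^\alpha-(g_1+g_2+w)^\alpha,
\]
which is non-decreasing in $g_1$ and $g_2$. So the change is always at least $-1$, and it is at least $2\gamma^\alpha-1=\frac12$ if $g_1,g_2\geq\gamma$. Earlier regions of perimeter less than $\beta$ belong to $\mathcal F_0$ and hence meet $\partial Q$. Thus, if $\min\{g_1,g_2\}<\gamma$, an endpoint of the chord lies within $2\beta$ of a side of $Q$, or within $\gamma$ of another region of perimeter at least $\beta$. By (C3), at most $C(k\beta)^{-2}$ regions can occur here. Each of these sides and regions is separated from $D$ by a tangent line of $\partial D$. By (C1), the corresponding values of $X$ have measure at most
\[
C\sqrt{\beta/k}+C(k\beta)^{-2}\sqrt{\gamma/k}\leq\frac k{24\pi},
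\]
if we choose first $c_1$ and then $c_2$ small enough. By (C2) this is at most one third of the length of the projection of $D$. The claim follows, and so $\Phi(\mathcal F)\geq\area(D_0)$.

On the other hand, the gaps of $\mathcal F$ are covered by the squares $Q_j$, and hence by the squares $T$ of their Whitney decompositions. No member of $\mathcal F$ is contained in a square $Q_j$, so by (C3) each $T$ meets at most $Ck^{-2}$ members. It therefore meets at most $Ck^{-2}+1$ gaps on each vertical line. By the subadditivity of $r\mapsto r^\alpha$,
\[
\Phi(\mathcal F)\leq C(k)\sum_T\diam(T)^{1+\alpha}\leq C'(k)\sum_jl_j^{1+\alpha}.
\]
This gives the required bound.
\end{proof}

\begin{proof}[Proof of the upper bound]
Since $K$ is non-decreasing and at most $2$, it suffices to treat $k=1/N$ for large integers $N$. A \textit{cell} is a set similar to one of the trapezoids
\[
T_\mu=\{0<X<1,\ 0<Y<1+\mu X\},\qquad0\leq\mu\leq1 .
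\]
Tilings are understood up to countably many segments. For $0<\mu\leq1$, the lines $X=(1+\mu)^{-j}$ cut the triangle $\{0<X<1,\ 0<Y<\mu X\}$ into cells whose diameters have sum at most $\sqrt5$. Every triangle is a union of two right triangles. Hence a triangle of diameter $d$ is tiled by cells $T'$ with $\sum\diam(T')^s\leq5d^s$ for all $s\geq1$.

Write $T=T_\mu$ as $\{\max_{i\leq4}l_i<0\}$, where the $l_i$ are affine functions with unit Euclidean gradients. Let $D=\{g<0\}$, where
\[
g(\zeta)=\frac1N\Big(|\zeta|^2+\log\sum_{i=1}^4e^{Nl_i(\zeta)}\Big).
\]
Then $D\subset T$, and $D$ contains the points of $T$ at distance more than $7/N$ from $\partial T$. In particular $\length(\partial D)\geq1$. On $\br T$ the Hessian of $g$ is at least $2/N$ and its gradient has norm at most $2$. So $\partial D$ is smooth, with curvature at least $1/N\geq k/\length(\partial D)$.

Put $\Pi_1=T$. For $n\geq2$, choose at most $CN^{n/2}$ points on $\partial D$ so that consecutive points differ by at most $N^{-n/2}$ both in arc-length and in tangent direction. Let $\Pi_n$ be the intersection of $\Pi_{n-1}$ with the supporting half-planes of $D$ at these points. For all $n\geq1$, the convex polygon $\Pi_n\supset D$ has at most $CN^{n/2}$ sides and lies within distance $CN^{-n}$ of $D$. Consider the square grid of mesh $N^{-n}$. The set $\Pi_n\setminus\Pi_{n+1}$ meets at most $CN^n$ of its squares. The two polygons have at most $CN^n$ vertices, and their boundaries cross the grid lines at most $CN^n$ times. Triangulating the resulting pieces, we tile $\Pi_n\setminus\Pi_{n+1}$ by at most $CN^n$ triangles of diameter at most $2N^{-n}$. Consequently $T\setminus\br D$ is tiled by cells $T'$ with
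\[
\sum\diam(T')^{1+\alpha}\leq C\sum_{n\geq1}N^{-n\alpha}\qquad(0<\alpha\leq1).
\]
For $\alpha=C'/\log N$, with $C'$ a large absolute constant, this is at most $\frac12\diam(T)^{1+\alpha}$.

Start with $\Omega=T_0$ and repeat the construction in every new cell. The regions obtained form a $k$-packing. Apart from countably many rectifiable curves, its residual set is covered for each $n$ by the cells of generation $n$, and these satisfy $\sum\diam(T')^{1+\alpha}\leq C2^{-n}$. Therefore $\dimh\mathcal S\leq1+C'/\log N$.
\end{proof}

\end{document}
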